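\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}

\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{pro}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{fact}[teo]{Fact}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{dfn}[teo]{Definition}
\newtheorem{exa}[teo]{Example}
\theoremstyle{remark}
\newtheorem{rem}[teo]{Remark}

\newcommand{\sX}{\mathscr X}
\newcommand{\sY}{\mathscr Y}
\newcommand{\sW}{\mathscr W}
\newcommand{\sO}{\mathscr O}
\newcommand{\sF}{\mathscr F}
\newcommand{\bC}{\mathbb C}
\newcommand{\bA}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\tB}{\widetilde{\mathcal B}}
\newcommand{\cG}{\mathcal G}
\newcommand{\Mst}{\overline{\mathcal M}_g}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}

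\begin{document}

\title[Semi-stable reduction for reduced curves]{Simultaneous semi-stable reduction for curves with arbitrary singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Casalaina-Martin and Laza showed that the wonderful blow-up of the Weyl cover resolves the rational map from the versal deformation of an ADE curve to $\overline M_g$. We remove the hypothesis on the singularities. For any generically smooth family of reduced complex curves, we resolve the map to the stack $\Mst$ by an explicit sequence of weighted blow-ups. We also express the minimal resolution as the blow-up of an ideal determined by this sequence. For ADE curves the construction recovers the wonderful blow-up. Among plane curve singularities, we prove that the minimal resolution of the versal deformation is smooth with normal crossings boundary exactly for the simple and the simple elliptic ones.
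\end{abstract}
\maketitle

\section*{Introduction}
By the theorem of Deligne and Mumford \cite{DM}, a one-parameter family of smooth curves acquires a stable limit after a finite base change. Over a base of higher dimension one must also blow up the base. De Jong \cite{dJ} proved that some alteration always suffices. However, to compare $\overline M_g$ with a moduli space of more singular curves, as in the Hassett--Keel program, one needs to know which alteration to take and which stable curves appear on it.

For curves with simple (ADE) singularities this was worked out by Casalaina-Martin and Laza \cite{CML}. They prove that the wonderful blow-up of the Weyl cover of a mini-versal deformation space maps to $\overline M_g$, and that a square root along the $A_{2n}$ divisors is necessary and sufficient to lift this map to $\Mst$. Fedorchuk \cite{Fe} gave a modular construction in types $A$ and $D$. The first approach rests on root systems and the second on hyperelliptic covers, and neither is available in general. This leaves the following question: \emph{for a family of curves with arbitrary singularities, which blow-ups of the base resolve the moduli map, and what is the smallest resolution?}

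We replace the root system by a grading. The conductor of a reduced curve singularity $p$ determines a degeneration of $p$ to a quasi-homogeneous singularity. From this we get weights on the deformation parameters of $p$, and numbers $\epsilon_p$ and $\chi_p$. We also get an upper semicontinuous invariant $\iota$ refining the Milnor number $\mu_p$ (Definition \ref{dfngr}). The weighted blow-up of the locus where $\iota$ is largest replaces each of the worst singularities by a projective curve with milder singularities. Repeating this step produces a nodal family.

To state the result, let $\cG$ and $\Gamma$ be the normalized graphs of the rational maps from the base to $\Mst$ and to $\overline M_g$. These are the minimal resolutions of the two maps (see \S\ref{secmin}). In some statements about minimality we use the following condition on a curve $X$. It ensures that stabilization does not erase a branch of a singularity.
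\begin{equation}\tag{$*$}\label{star}
\parbox{0.85\textwidth}{Every rational component of the normalization of $X$ contains at least two points lying over singular points of $X$.}
\end{equation}

\begin{mainthm}
Let $\sX\to B$ be a family of reduced curves of arithmetic genus $g\ge2$ over a normal complex variety, with smooth general fiber.
\begin{enumerate}
\item Repeated weighted blow-up along the maximal locus of $\iota$ ends after finitely many steps. The result is a proper birational morphism $\rho:\tB\to B$ from a normal Deligne--Mumford stack, together with an explicit nodal model of $\sX$ over $\tB$. In particular, $\rho$ resolves the map $B\dashrightarrow\Mst$.
\item Let $E_p$ be the exceptional divisors of these blow-ups, and let $\widetilde\Delta$ be the pull-back of the boundary of $\Mst$. For $m$ sufficiently divisible, $\Gamma$ is the blow-up of $B$ along $\rho_*\sO(-mA)$, where $A=12\sum\chi_pE_p+\widetilde\Delta$. If the fibers are Gorenstein and satisfy \eqref{star}, one can take $A=\sum\epsilon_p(\mu_p-1)E_p$.
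\item Let $\sX\to B$ be a mini-versal deformation of a curve $X$ with planar singularities satisfying \eqref{star}. Then $\cG$ is smooth with normal crossings boundary over a neighborhood of $[X]$ if and only if every singularity of $X$ is simple or simple elliptic. In that case $\cG=\tB$.
\end{enumerate}
\end{mainthm}

The three parts are proved in Theorem \ref{teomain}, Theorem \ref{teoideal}, and Theorems \ref{teosmooth}, \ref{teomin} and \ref{teoconv} respectively. For an ADE curve, the normalized pull-back of $\tB$ to the Weyl cover is the wonderful blow-up with a square root along the $A_{2n}$ divisors (Proposition \ref{proweyl}). Thus (1) extends the resolution of \cite{CML} to all reduced curves. Part (3) shows that this resolution is minimal modulo the Weyl group. It also shows that for planar singularities beyond the simple elliptic ones, no resolution is at once minimal, smooth and normal crossings.

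Several ingredients come from earlier work. The new components of the fibers are the negative weight deformations of Pinkham \cite{Pi}. For Gorenstein singularities, the grading appears in the work of Chen--Yu \cite{CY} and Tasin--Viviani \cite{TV}. The plan of blowing up the worst locus with weights follows Abramovich--Temkin--W{\l}odarczyk \cite{ATW} and McQuillan \cite{Mc}. Section \ref{secother} gives more detail.

\subsection*{Outline of the paper}
In Section \ref{secgr} we define the graded model of a singularity and the invariant $\iota$. In Section \ref{secdef} we show that, in the versal deformation of the graded model, $\iota$ drops as soon as a parameter of positive degree is nonzero. This is the main step. Section \ref{secblow} constructs the weighted blow-up, shows that it is independent of all choices, and proves (1). After a discussion of related work in Section \ref{secother}, we prove (2) in Section \ref{secmin}. The two directions of (3) occupy Sections \ref{secsimple} and \ref{seccusp}.

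\subsection*{Notation and conventions}
We work over $\bC$. A \textbf{curve} is reduced, connected and projective, unless it is described as affine or as a germ. Families are flat. The base $B$ is a normal irreducible variety or Deligne--Mumford stack of finite type, and the locus $B^\circ$ of smooth fibers is assumed nonempty. A morphism $B'\to B$ with $B'$ normal and irreducible is \textbf{admissible} if its image meets $B^\circ$. The \textbf{boundary} of $B'$ is then the reduced preimage of $B\setminus B^\circ$.

We put $R=\bC[[\tau]]$. An \textbf{arc} in $B$, or in a space over $B$, is a morphism from $\Spec R$ whose generic point lies over $B^\circ$. On a normal variety, a rational function with nonnegative order along all arcs is regular. Two ideals with the same order along all arcs have the same normalized blow-up.

For a tuple $x$ of homogeneous coordinates and $\gamma\in\Gm$, we write $\gamma\cdot x=(\gamma^{\deg x_j}x_j)_j$. The \textbf{simple elliptic} plane curve singularities are $X_9$ (four concurrent lines) and $J_{10}$ (three distinct parabolas $y=\alpha_ix^2$). See \cite{AGV} for Arnold's classification.

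\section{The graded model of a curve singularity}\label{secgr}
In this section we attach a quasi-homogeneous singularity to each reduced curve singularity, and we use it to order the singularities in a family.

\subsection{Weights from the conductor}
Let $p$ be a singular point of a curve $X$. Write $\sO\subset\tilde\sO=\prod_{i=1}^r\bC[[z_i]]$ for its complete local ring and the normalization. Put $\delta=\dim\tilde\sO/\sO$ and $\mu=2\delta-r+1$. Then $\mu\ge\delta\ge r-1$, and $\mu=1$ only for a node.

The conductor has the form $\prod z_i^{c_i}\bC[[z_i]]$ with $c_i\ge1$. One has $\sum c_i\le2\delta$, with equality exactly in the Gorenstein case. The dualizing module consists of the meromorphic forms $\eta$ such that $f\eta$ has total residue zero for all $f\in\sO$. These forms have poles of order at most $c_i$ on the $i$-th branch, and a general one has poles of order exactly $c_i$ (see \cite[Ch.~IV]{Se}).

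\begin{dfn}[Graded model]\label{dfngr}
Set $w_i=1/(c_i-1)$ if $c_i\ge2$, and $w_i=2$ if $c_i=1$. Let $\epsilon>0$ be the rational number for which the $k_i=\epsilon w_i$ are integers with greatest common divisor one. Give $z_i$ degree $k_i$, and filter $\tilde\sO$ and $\sO$ by order. The \textbf{graded model} of $p$ is the affine curve
\[
Y=\Spec\gr\sO,\qquad \gr\sO\subset\textstyle\prod\bC[z_i].
\]
The \textbf{gaps} of $p$ are the degrees of a homogeneous basis of $\prod\bC[z_i]/\gr\sO$, and $\chi$ is their sum. We set
\[
\iota(p)=\Big(\mu,\ -\sum c_i,\ -\chi\Big)\in\mathbb Z^3,
\]
ordered lexicographically. At a smooth point we set $\iota=(0,0,0)$.
\end{dfn}

The definition gives
\begin{equation}\label{eqc}
c_i=\lfloor\epsilon/k_i\rfloor+1,
\end{equation}
so all gaps are at most $\epsilon$. A bound on $\mu$ bounds $r$, $\delta$, the $c_i$, the $k_i$ and $\chi$. Hence only finitely many values of $\iota$ lie below a given one.

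\begin{lem}\label{lemgr}
The singularity $(Y,0)$ has the same $r$, $\delta$ and $c_i$ as $p$. Consequently $Y$ is its own graded model, and $\iota(Y,0)=\iota(p)$.
\end{lem}
\begin{proof}
The claim is clear for $r$ and $\delta$, and clearly $1\le c_i(Y)\le c_i$. Suppose some $c_i\ge2$, and let $\eta$ be a general element of the dualizing module. Give $dz_i$ degree $k_i$. The lowest term of $\eta$ has degree $-\epsilon$, and it has a pole of order $c_i$ on every branch with $c_i\ge2$. Its product with the lowest term of any $f\in\sO$ has total residue zero. Indeed, this is automatic unless the product has degree zero, and in that case its residue is the residue of $f\eta$. So the lowest term of $\eta$ lies in the dualizing module of $Y$, and $c_i(Y)\ge c_i$.
\end{proof}

\begin{exa}\label{exagr}
If $r=1$, then $Y$ is the monomial curve of the semigroup of $p$, as in Teissier \cite{Te}. For the plane branch $(z^4,z^6+z^7)$ it is the space curve $\Spec\bC[z^4,z^6,z^{13}]$.

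A quasi-homogeneous Gorenstein singularity other than a node, graded so that $\Gm$ acts faithfully, is its own graded model. To see this, note that a homogeneous generator of the dualizing module has degree $(1-c_i)\deg z_i$ for every $i$. This common value is not zero, since otherwise $2\delta=r$ and $\mu=1$. Hence $\deg z_i=k_i$, and the generator has degree $-\epsilon$.
\end{exa}

\subsection{Semicontinuity}
We need the following results of Buchweitz--Greuel and Teissier (see \cite[\S\S4--5]{BG}).

\begin{fact}\label{factBG}
Consider a deformation of a reduced curve germ over a disc, with a section $\sigma$ through the singular point. Then $\mu(\sigma(\tau))\le\mu(\sigma(0))$ for small $\tau$. If equality holds for all small $\tau$, then the fibers are smooth away from $\sigma$, the numbers $\delta$ and $r$ are constant along $\sigma$, and the normalization of the total space normalizes every fiber.
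\end{fact}

\begin{pro}\label{prousc}
The function $\iota$ is upper semicontinuous on the total space of any family of reduced, possibly affine, curves. If it is constant along a section over a disc, then so are $r$, $\delta$ and each $c_i$.
\end{pro}
\begin{proof}
The function is constructible, because a family with a section can generically be normalized simultaneously, and the dimensions that define $\iota$ are then generically constant. So it suffices to treat a section $\sigma$ over a disc. By Fact \ref{factBG} we may assume that $\mu$ is constant. The normalization is then a disjoint union of $r$ smooth families, each containing one section over $\sigma$. Choose coordinates $z_i$ vanishing on these sections. The local rings become a family of subspaces $\sO_\tau\subset\prod\bC[[z_i]]$ of codimension $\delta$, all containing $\prod z_i^{2\delta}\bC[[z_i]]$.

The condition $c_i\le c$ is closed, so $c_i(0)\le c_i(\tau)$. If equality holds for all $i$, the weights are constant. The number of gaps smaller than $n$ is the codimension of $\sO_\tau+\{\text{order}\ge n\}$, which can only go up at $\tau=0$. The total number of gaps is $\delta$, so $\chi(0)\le\chi(\tau)$.
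\end{proof}

\section{Graded versal deformations}\label{secdef}
We now locate the maximal locus of $\iota$ in the versal deformation of a graded model. We use two standard results on isolated singularities (see Artin \cite[\S4]{Ar}, Elkik \cite{El}, and \cite[Ch.~II]{GLS}).

\begin{fact}\label{factvers}
Let $\sY\to S$ be a family of finite type that is formally versal for an isolated singularity $y$ of a fiber. Then it is versal for the singularities near $y$ of all nearby fibers. Moreover, any family with the singularity $y$ at a point is induced from $\sY\to S$ near that point, \'etale locally on the source and on the base.
\end{fact}

\subsection{The graded family}
Fix a graded model $Y$ with $\mu\ge2$, and write $\iota(Y)=\iota(Y,0)$.

\begin{dfn}[Graded versal family]
A \textbf{graded versal family} for $Y$ is a $\Gm$-equivariant affine family $\sY\to S$, with fiber $Y$ over a fixed point $0$, which is mini-versal for $(Y,0)$. We require it to come with equivariant closed embeddings
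\[
S\subset\bA_a\times\bA_e,\qquad\sY\subset\bA_x\times S,
\]
in affine spaces whose coordinates vanish at the singular point of $Y$ and satisfy
\[
\deg x_j>0,\qquad d_l:=\deg a_l>0,\qquad\deg e_n\le0 .
\]
We write $e^0$ for the tuple obtained from $e$ by replacing the coordinates of negative degree by zero.
\end{dfn}

Formally, such a family was constructed by Pinkham \cite{Pi}. To get an algebraic one, complete $Y$ by smooth points $q_i$ at infinity. Embed the completion by $\sO(n\sum q_i)$ with $n\gg0$, using a basis that consists of $1$ and homogeneous functions $x_j$ of positive degree. The Hilbert point is fixed by $\Gm$, and it has an invariant affine neighborhood. Since $H^1(\sO(1))=0$ and we are in dimension one, the map from embedded deformations to deformations of $(Y,0)$ is smooth. Cut the neighborhood down by homogeneous functions whose differentials are dual to a basis of the kernel of the Kodaira--Spencer map. Finally, remove the hyperplane at infinity from the universal curve.

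\begin{pro}\label{prokey}
There is an open neighborhood $U\subset\sY$ of the origin, the nonvanishing locus of a function of degree zero, on which the fibers are reduced and the following hold.
\begin{enumerate}
\item[(a)] We have $\iota\le\iota(Y)$ on $U$, with equality exactly on $U\cap\{x=a=0\}$. This set is open in $\{0\}\times(S\cap\{a=0\})$.
\item[(b)] At a point $(0,0,e)\in U$, the numbers $k_i$ and $\epsilon$ are those of $Y$, and the graded model is the fiber of $\sY$ over $(0,e^0)$.
\end{enumerate}
\end{pro}
\begin{proof}
Functions of degree zero separate disjoint closed invariant sets. So it suffices to find an invariant open neighborhood with these properties. We start with one on which the fibers are reduced curves and $\iota\le\iota(Y)$. Let $Z$ be its closed invariant subset where $\iota=\iota(Y)$.

\smallskip
\emph{Step 1: the only point $y=(x,a,0)$ of $Z$ is the origin.}
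The orbit $\tau\mapsto\tau\cdot y$ extends over $\tau=0$. Pulling back $\sY$, we get a family $\Spec\mathscr A\to\bA^1_\tau$ with central fiber $Y$, where $\mathscr A$ is positively graded and $\deg\tau=1$. It has a section along which $\iota$ is constant.

By Fact \ref{factBG} and the graded Nakayama lemma, the normalization of $\mathscr A$ is $\tilde{\mathscr A}=\prod\bC[\tau,z_i]$ with $\deg z_i=k_i$. Moreover $\tilde{\mathscr A}/\mathscr A$ is free over $\bC[\tau]$ and is supported on the section. The preimage of the section in the $i$-th component is an invariant section, so it has the form $z_i=\alpha_i\tau^{k_i}$. After a translation we may assume $\alpha_i=0$.

The ring $\mathscr A_1=\mathscr A/(\tau-1)\subset\prod\bC[z_i]$ contains all monomials of large degree. The highest terms of its elements span $\sO(Y)$. The lowest terms span the ring of the graded model of $y$, because $y$ has the same $c_i$ as $Y$. Let $n$ be large. In the part of $\mathscr A_1$ of degree at most $n$, choose a basis adapted both to the filtration by degree and to the filtration by order. The sum of the degrees of the basis elements, minus the sum of their orders, equals $\chi(y)-\chi(Y)=0$. So every basis element is homogeneous. Hence $\mathscr A_1=\sO(Y)$ and $\mathscr A=\sO(Y)[\tau]$. In other words, the family has a graded trivialization.

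Next, $\sO(Y)$ has no nonzero derivation of negative degree. Indeed, a derivation extends to the normalization by Seidenberg's theorem \cite{Sei}. It therefore preserves the conductor, and so it vanishes at each point $z_i=0$. It follows that a graded $\bC[\tau]$-automorphism of $\sO(Y)[\tau]/(\tau^d)$ which is the identity modulo $\tau$ is the identity.

Suppose $a\ne0$, and let $d$ be the least degree of a nonzero $a_l$. Modulo $\tau^d$ the map $\bA^1\to S$ is constant, which gives a second graded trivialization to this order. By the previous paragraph it agrees with the first one, so it extends modulo $\tau^{d+1}$. The obstruction to extending it is the Kodaira--Spencer class of the coefficient of $\tau^d$ in $\tau\cdot a$. This class is nonzero by mini-versality, a contradiction. Hence $a=0$. Then $x=0$, since $Y$ is smooth away from the origin.

\smallskip
\emph{Step 2: near the origin, $Z\subset\{x=a=0\}$.}
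Suppose not. Then there is a sequence of points of $Z$ with $(x,a)\ne0$ tending to the origin in the classical topology. Rescale each point by $\Gm$ so that $(x,a)$ has norm one. The scaling factors tend to infinity, so the coordinates $e$ still tend to zero. A subsequence converges to a point $(x,a,0)\ne0$. This point lies in every invariant neighborhood of the origin, and hence in $Z$, contradicting Step 1. We now discard the components of $Z$ that miss the origin.

\smallskip
\emph{Step 3: the converse.}
The ideal of $Y$ is generated in positive degrees. By flatness, on an invariant neighborhood of the origin the ideal of $\sY$ in $\bA_x\times S$ is generated by homogeneous lifts of these generators. The lifts vanish when $x=a=0$, which gives the openness in (a). We also discard the fibers over the connected components of $S^{\Gm}$ that do not contain $0$.

Let $y=(0,0,e)\in U$, and let $Y'$ be the fiber over $(0,e^0)$. It is a reduced graded curve contained in $U$, and by flatness it has the Hilbert function of $Y$. For large $n$ this function counts the branches whose weight divides $n$. Hence $Y'$ has the same weights $k_i$ as $Y$, and the same gaps with respect to these weights.

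Pull back $\sY$ along $v\mapsto(0,v^{-1}\cdot e)$, for $v\in\bA^1$. This flat family is the degeneration of the fiber through $y$ to its weighted tangent cone, so that cone is $Y'$. The total space is smooth along $Y'\setminus0$. Removing $x=0$ and dividing by $\Gm$, we obtain the normalization of the fiber at $y$. It has one branch for each branch of $Y'$, with local parameter $v^{k_i}$ on a slice to the action.

A function of weighted order $n$ in $x$ pulls back to $v^nf$, where $f|_{Y'}\ne0$. As $Y'$ is reduced, $f$ is nonzero on some branch. Hence the filtration by weighted order in $x$ is the filtration defined by the weights $k_i$ on the branches of $y$.

So $y$ has the same $r$ and $\delta$ as $Y$, and its gaps for these weights are at most $\epsilon$. By \eqref{eqc} this gives $c_i(y)\le c_i(Y)$. Since $\iota(y)\le\iota(Y)$, equality holds for all $i$. Thus the $k_i$ are the weights of Definition \ref{dfngr} at $y$, and both (a) and (b) follow.
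\end{proof}

\subsection{Charts}
Now let $\sX\to B$ be a family of curves, and let $p$ be a point with $\mu\ge2$.

\begin{dfn}[Chart]
A \textbf{chart} at $p$ consists of a graded versal family $\sY\to S$ and, after passing to \'etale neighborhoods, a morphism $B\to S$ and an \'etale $B$-morphism $\sX\to U\times_SB$ sending $p$ to a point with $x=a=0$.
\end{dfn}

We regard $a$ and $e$ as functions on $B$, and $x$ as functions on $\sX$.

\begin{cor}\label{corchart}
There is a chart at $p$ in which $Y$ is the graded model of $p$. In any chart at $p$, the locus $\iota=\iota(p)$ is given by $x=a=0$, and the chart is a chart at each point of this locus.
\end{cor}
\begin{proof}
The Rees algebra of the filtration gives a deformation of $Y$ with a section, along which the nearby fibers have the singularity $p$. So this singularity occurs at points of $U$ arbitrarily close to the origin. At these points $x=a=0$, by Lemma \ref{lemgr} and Proposition \ref{prokey}. Now apply Fact \ref{factvers}. The second statement is Proposition \ref{prokey}(a).
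\end{proof}

\section{Weighted blow-ups and morphisms to the moduli stack $\Mst$}\label{secblow}
We first describe the modification of the family in a chart. We then show that it is intrinsic, and iterate it.

\subsection{Inserting a tail}
Fix a chart at $p$. Let $B'\to B$ be admissible, where $B'$ is a variety or $\Spec R$. Let $t\ne0$ be a function on $B'$ such that $a=t\cdot a'$ for some regular functions $a'$. For a common multiple $M$ of the $\deg x_j$, let
\[
\nu:\sX'\to\sX\times_BB'
\]
be the normalized blow-up of the ideal $J$ generated by $t^M$ and the $x_j^{M/\deg x_j}$.

\begin{pro}\label{protail}
The morphism $\sX'\to B'$ is a family of curves, and its formation commutes with admissible base change. Over a point with $t=0$, the new fiber is obtained from the old one by normalizing the point $x=0$ and attaching a curve
\[
T=T^\circ\cup\{q_1,\dots,q_r\},
\]
with $q_i$ glued to the $i$-th branch. Here $T^\circ\subset U$ is the fiber of $\sY$ over $(a',e^0)$. Near $T^\circ$, the family is the pull-back of $\sY$ along $(a',t^{-1}\cdot e)$. At $q_i$ it has the local equation $\xi\zeta=t^{k_i}$.
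\end{pro}

We call $T$ the \textbf{tail}. Note that $t^{-1}\cdot e$ is regular, because $\deg e\le0$.

\begin{proof}
We may replace $\sX$ by $U\times_SB$. Let $H\subset B'\times\bA^2$ be defined by $uv=t$, with $\deg u=1$ and $\deg v=-1$. The map $(u\cdot a',v^{-1}\cdot e)$ on $H$ equals $v^{-1}\cdot(a,e)$ where $v\ne0$. It therefore defines an equivariant morphism $H\to S$. Let $\sW=U\times_SH$, with fiber coordinates $x'$, and set
\[
\sX''=(\sW\setminus\{u=x'=0\})/\Gm=\Proj\sO(\sW)_{\ge0}.
\]
The morphisms $\sW\to H\to B'$ are flat. Taking the part of degree zero preserves flatness and commutes with base change. So $\sX''\to B'$ is flat and commutes with base change. The equation $x=v\cdot x'$ defines a morphism $\sX''\to U\times_SB'$. It is projective, because the monomials of degree zero in $u,v,x'$ are monomials in $t$ and $x$. It is an isomorphism over $(t,x)\ne0$, since there we can normalize $v=1$.

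Where $u\ne0$ we can normalize $u=1$ and $v=t$. This gives the pull-back of the graded family along $(a',t^{-1}\cdot e)$. The whole fiber $T^\circ$ lies in $U$, because functions of degree zero take the same value on it as at $(0,0,e)$.

The remaining points have $u=v=0$. By Proposition \ref{prokey}(b) they are the $r$ one-dimensional orbits of the graded model, and the $i$-th has a cyclic stabilizer of order $k_i$. The morphism $\sW\to H$ is smooth along these orbits, so a slice to the action is \'etale over $H$. The quotient of the slice by the stabilizer has the equation $u^{k_i}v^{k_i}=t^{k_i}$.

This proves the description of the fibers. They are reduced and the general one is smooth, so $\sX''$ is normal. Finally, $J$ generates the ideal $(v^M)$, which is the relatively ample invertible sheaf $\sO(M)$. Hence $\sX''=\sX'$.
\end{proof}

A \textbf{special point} of a component of $T$ is a point of its normalization that lies over some $q_i$ or over a singular point of $T$. We call a component \textbf{unstable} if it is rational with at most two special points, and \textbf{stable} otherwise.

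\begin{lem}\label{lemtail}
The tail is connected, and $\mu=2p_a(T)+r-1$. Every component contains some $q_i$. An unstable component has exactly two special points: one $q_i$, and one point over a singularity of $T$.
\end{lem}
\begin{proof}
Connectedness follows from Zariski's main theorem. The arithmetic genus of the fibers is unchanged, so $\delta=p_a(T)+r-1$, which gives the formula. Every component contains some $q_i$ because $T^\circ$ is affine. A rational component that contains no singular point of $T$ is all of $T$, and then $r=\mu+1\ge3$.
\end{proof}

\subsection{Independence of the chart}
For a chart at $p$, define the \textbf{depth} of an arc in $B$ to be
\[
h_p=\min_l\frac{\ord a_l}{d_l}.
\]
It is finite, because the fibers over $a=0$ are singular. A function $t$ on $B'$ has order $h_p$ along all arcs if and only if $a=t\cdot a'$ with regular functions $a'_l$ that have no common zero.

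\begin{pro}\label{proindep}
The depth does not depend on the chart. If $t$ has order $h_p$ along all arcs in $B'$, then $\sX'$ does not depend on the chart either.
\end{pro}
\begin{proof}
Take two charts and an arc, with depths $h\le h'$. By Corollary \ref{corchart} the two depths vanish together, and otherwise we may assume that the arc is centered at the image of $p$. We are free to replace $\tau$ by a root of it, so we may assume that $h$ is an integer. With $t=\tau^h$, each chart gives a modification $\sX'$ of the normal surface $\sX_R$. We claim that $\sX'$ is determined by $\sX_R$, $p$ and $h$.

By semi-stable reduction over $R$, we may assume that the minimal resolution $\mathscr C\to\sX'$ has a reduced nodal special fiber. A $(-1)$-curve of $\mathscr C$ over $p$ would be a smooth rational curve meeting the rest of the fiber once. By minimality it would be the strict transform of a component of $T$. This is impossible by Lemma \ref{lemtail}, since each special point gives a branch of a node. Hence, over $p$, the surface $\mathscr C$ is the minimal resolution of $\sX_R$.

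The point $q_i$ has equation $\xi\zeta=\tau^{hk_i}$, so it is resolved by a chain of $hk_i-1$ curves. The component of $T$ through $q_i$ is therefore the $hk_i$-th exceptional curve that one meets in $\mathscr C$, starting from the $i$-th branch of $p$. This determines all components of $T$. A normal modification of a surface is determined by its exceptional curves, so the claim follows.

In the first chart $a'\ne0$ at the closed point, so $\iota<\iota(p)$ on $T$ by Proposition \ref{prokey}(a). If $h'>h$, then $a'=0$ at the closed point in the second chart, and $T$ has a point with $\iota=\iota(p)$. Hence $h=h'$.

For the last statement, use the same $M$ in both charts. An arc in $\sX\times_BB'$ is a section of the family over an arc in $B'$. The order of $J$ along it is the intersection number of the lifted section with the Cartier divisor $MhT$. By the claim, this number does not depend on the chart. So neither does the normalized blow-up of $J$.
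\end{proof}

\subsection{The resolution}
Suppose that some fiber of $\sX\to B$ is not nodal. Let $Z\subset\sX$ be the closed set where $\iota$ takes its maximum. It is finite over $B$. \'Etale locally near $b\in B$, it is a disjoint union of pieces indexed by the points $p\in Z$ over $b$. In a chart at $p$, the corresponding piece maps onto $\{a=0\}$. The weighted blow-up of the functions $a_l$ with weights $d_l$ is the closure of $\{t\ne0\}$ in the quotient stack
\[
\big[\{(b,t,a'):a(b)=t\cdot a',\ a'\ne0\}\,/\,\Gm\big],\qquad\deg t=-1,\quad\deg a'_l=d_l .
\]
It is a Deligne--Mumford stack, proper and birational over $B$.

\begin{dfn}[Blow-up of the maximal locus]\label{dfnstep}
Let $B_1\to B$ be the normalized main component of the fiber product of these weighted blow-ups, taken over all $p\in Z$ above $b$. Let $E_p\subset B_1$ be the Cartier divisor $t=0$ belonging to $p$. Let $\sX_1\to B_1$ be the family obtained by applying Proposition \ref{protail} at each $p$.
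\end{dfn}

The stack $B_1$ has the following universal property.
\begin{equation}\label{eqlift}
\parbox{0.85\textwidth}{An admissible morphism $B'\to B$ lifts to $B_1$ if and only if, \'etale locally on $B'$, each $h_p$ is the order function of a Cartier divisor. The lift is unique up to a unique isomorphism.}
\end{equation}
By Proposition \ref{proindep}, the local constructions of $B_1$ and $\sX_1$ are therefore uniquely isomorphic on overlaps, and they glue.

\begin{teo}\label{teomain}
The maximum of $\iota$ on $\sX_1$ is smaller than on $\sX$. Repeating the construction gives a finite sequence
\[
\rho:\tB=B_N\to\dots\to B_1\to B_0=B
\]
such that $\sX_N\to B_N$ is a family of nodal curves. The morphism $\rho$ is proper, and it is an isomorphism over the locus of nodal fibers. The number $N$ is bounded in terms of the largest Milnor number in the family. If $g\ge2$, the moduli map extends to a morphism $\varphi:\tB\to\Mst$.

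For an admissible $B'\to B$ of finite type, the sequence for $B'$ consists of the normalized main components of the $B_j\times_BB'$, with trivial steps omitted.
\end{teo}
\begin{proof}
The new points of $\sX_1$ are the nodes $q_i$ and the points of the affine tails $T^\circ$. Since $a'\ne0$ on $B_1$, Proposition \ref{prokey}(a) shows that $\iota$ is below its old maximum on $T^\circ$. Only finitely many values of $\iota$ lie below a given one. So after a bounded number of steps $\mu\le1$ everywhere, and the family is nodal. Its stabilization defines $\varphi$. The last statement holds because charts pull back to charts.
\end{proof}

\begin{rem}\label{remstar}
By Lemma \ref{lemtail}, a fiber $X_b$ satisfies \eqref{star} if and only if one, equivalently every, fiber of $\sX_N$ over $\rho^{-1}(b)$ is semi-stable. As $\rho$ is proper, \eqref{star} is an open condition on $B$.
\end{rem}

\begin{exa}\label{exaqh}
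Let $Y$ be a quasi-homogeneous plane curve $f=0$. Split a monomial basis of its Tjurina algebra into the monomials $m_l$ of degree less than $\deg f$ and the remaining monomials $m'_n$. Then
\[
f+\sum a_lm_l+\sum e_nm'_n=0
\]
is a graded versal family. The first step blows up the $a_l$ with weights $d_l=\deg f-\deg m_l$. The tails over the origin are the curves $f+\sum a'_lm_l=0$.
\end{exa}

\section{Connections with other work}\label{secother}

\subsection{Local stable reduction}
Pinkham \cite{Pi} interpreted the negative weight deformations of a graded singularity as projective curves. These are our tails. Hassett \cite{Ha} studied the stable limits of plane curve singularities in one-parameter families, and found tails of this kind for toric and quasi-toric singularities. Wewers \cite{We} resolves a smoothing of a cusp by one weighted blow-up, in any residue characteristic, and raises the problem of treating other singularities. For a cusp, the depth $h_p$ corresponds to his optimal parameter $t_{\max}$. Our argument is limited to characteristic zero.

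\subsection{Gorenstein singularities with $\Gm$-action}
The weights $1/(c_i-1)$ are those used by Chen--Yu \cite{CY} to relate graded Gorenstein singularities to strata of differentials. Tasin--Viviani \cite{TV} prove that every non-nodal Gorenstein singularity degenerates isotrivially to a graded one with the same conductor. This is the Gorenstein case of Lemma \ref{lemgr}. The coefficients in Theorem \ref{teoideal} below are characters of the kind computed by Alper--Fedorchuk--Smyth \cite{AFS}.

\subsection{Weighted resolution}
In \cite{ATW} and \cite{Mc}, a variety is resolved by repeatedly blowing up the maximal locus of an invariant, with weights. Theorem \ref{teomain} follows the same pattern, with an invariant of the fibers. By the extension theorem of de Jong--Oort \cite{dJO}, any log resolution of the discriminant also resolves the map to $\overline M_g$. That is the route taken in \cite{CML}, where root systems supply an explicit log resolution. We do not use the extension theorem, and we do not need to resolve the discriminant.

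\subsection{Results of Fedorchuk}
In types $A$ and $D$, Fedorchuk \cite{Fe} obtains a functorial reduction that improves the singularities step by step. He also identifies the stacks of stable limits with iterated weighted blow-ups of weighted projective stacks. For these two types, the results of Section \ref{secsimple} are therefore essentially due to him.

\section{The minimal resolution}\label{secmin}
From now on $B$ is a normal variety and $g\ge2$. Let $\cG$ be the normalization of $B\times\Mst$ in $B^\circ$, which maps to it by the graph of the moduli map. Thus $\cG\to B\times\Mst$ is finite and representable, and $\cG\to B$ is proper and birational. An admissible morphism $B'\to B$ factors through $\cG$ exactly when the smooth part of the family extends to a stable family over $B'$. The coarse space of $\cG$ is the normalized graph $\Gamma$ of $B\dashrightarrow\overline M_g$.

There is a proper birational morphism $\tB\to\cG$, and it need not be finite. For instance, in the mini-versal deformation of the three coordinate axes in $\bA^3$, the first step creates a fiber of dimension two, while all tails stabilize to the single point of $\overline M_{0,3}$. In this section we identify the contraction.

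By Proposition \ref{prokey}, the numbers $\mu_p$, $\chi_p$ and $\epsilon_p$ are locally constant on each center $Z$. So sums such as $\sum\chi_pE_p$ are globally defined. We take these sums over all steps of the construction and pull them back to $\tB$. Let $\widetilde\Delta$ be the pull-back under $\varphi$ of the boundary divisor of $\Mst$.

\begin{teo}\label{teoideal}
For $m$ sufficiently divisible, $\Gamma$ is the blow-up of $B$ along the ideal $\rho_*\sO(-mA)$, where
\[
A=12\sum\chi_pE_p+\widetilde\Delta .
\]
If the fibers of $\sX\to B$ are Gorenstein and satisfy \eqref{star}, the same holds with
\[
A=\sum\epsilon_p(\mu_p-1)E_p .
\]
\end{teo}
\begin{proof}
The class $\kappa$ is ample on $\overline M_g$ (see \cite{CH}), so its pull-back to $\Gamma$ is ample over $B$. As $\Gamma$ is normal and $A$ is effective, it suffices to show that $\varphi^*\kappa$ is linearly equivalent to $-A$ modulo line bundles from $B$. By Mumford's relation, $\varphi^*\kappa=12\varphi^*\lambda-\widetilde\Delta$.

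We compare the relevant line bundles before and after one step. They are canonically isomorphic over $B^\circ$, so it is enough to compute the order of this isomorphism along an arc. Let $h=\ord t$, and use the notation of the proof of Proposition \ref{protail} with $B'=\Spec R$.

\smallskip
\emph{The class $\lambda$.}
For any family of curves $\pi$, the Hodge class is dual to $\det R^1\pi_*\sO$, and it is not changed by stabilization. We show that $R^1\nu_*\sO_{\sX'}$ has length $h\chi$ at $p$. By the Leray sequence, each step then changes $\lambda$ by $-\sum\chi_pE_p$, which gives the first formula.

The ring $G=\sO(\sW)/(v)$ is nonnegatively graded and flat over $(R/t)[u]$. The quotient $G/(\tau,u)$ is the ring of the graded model of $p$. So $G$ is Cohen--Macaulay of dimension two. Writing $H^i_+$ for local cohomology at the irrelevant ideal, we get
\[
H^0(\Proj G,\sO(n))=G_n,\qquad H^1(\Proj G,\sO(n))=H^2_+(G)_n .
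\]
Let $\sF_n$ be the sheaf of functions of degree $n$ on $\sX''$. The sequence
\[
0\to\sF_{n+1}\xrightarrow{\,v\,}\sF_n\to\sO_{\Proj G}(n)\to0
\]
is exact on global sections, and $H^1(\sF_n)=0$ for $n\gg0$. So the length of $R^1\nu_*\sO$ is the sum of the lengths of $H^2_+(G)_n$ over $n\ge0$.

Multiplication by $u$ gives exact sequences
\[
0\to H^1_+(G/u)_{n+1}\to H^2_+(G)_n\to H^2_+(G)_{n+1}\to0 .
\]
The module $G/u$ is filtered by $h$ copies of the ring of the graded model. So for $n\ge0$, the length of $H^1_+(G/u)_{n+1}$ is $h$ times the number of gaps equal to $n+1$. Thus the length of $H^2_+(G)_n$ is $h$ times the number of gaps greater than $n$. The sum over $n\ge0$ is $h\chi$.

\smallskip
\emph{The Gorenstein case.}
By Lemma \ref{lemgr}, the graded model of a Gorenstein singularity is Gorenstein. By Example \ref{exagr} we may choose $U$ so that $\omega_{U/S}$ is generated by a homogeneous section $\eta$ of degree $-\epsilon$. In particular, the new fibers are Gorenstein. On the chart $u=1$ the map $\nu$ is the action of $t$, so $\nu^*\eta=t^{-\epsilon}\eta$. Hence
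\[
\omega_{\sX'}=\nu^*\omega_{\sX}(-\epsilon hT).
\]
The equations at the $q_i$ give $T^2=-\sum1/(hk_i)$. Since $\epsilon/k_i=c_i-1$ and $\sum(c_i-1)=\mu-1$, we obtain
\[
(\epsilon hT)^2=-\epsilon h(\mu-1).
\]
So each step changes the Deligne pairing $\langle\omega,\omega\rangle$ by $-\sum\epsilon_p(\mu_p-1)E_p$. Under \eqref{star} the family $\sX_N$ is semi-stable. Its dualizing sheaf is then pulled back from the stabilization, and its Deligne pairing is $\varphi^*\kappa$.
\end{proof}

\section{Simple and simple elliptic singularities}\label{secsimple}
These singularities are quasi-homogeneous plane curves $f=0$, and their deformations have only singularities from the same list. In the family of Example \ref{exaqh} there is no parameter $e$ in the simple case. In the simple elliptic case there is a single one, of degree zero. We use these families as charts throughout the section.

\subsection{Smoothness and the wonderful blow-up}

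\begin{teo}\label{teosmooth}
Let $\sX\to B$ be a sufficiently small mini-versal deformation of a curve with simple and simple elliptic singularities. Then each $B_j$ is smooth, and the boundary of $\tB$ has normal crossings.
\end{teo}
\begin{proof}
We show by induction that, locally in the smooth topology near any point of $B_j$, there is a smooth morphism
\[
B_j\to\bA^n\times\prod_qS_q .
\]
Here the coordinates on $\bA^n$ are the parameters $t$ of the exceptional divisors through the point. The index $q$ runs over the singular points of the fiber other than the attaching nodes $q_i$. The map to the affine space $S_q$ of Example \ref{exaqh} induces the family near $q$.

For $j=0$ this holds because there are no local-to-global obstructions on a curve. The next step replaces some factors $S_p$ by
\[
\big[\big(\bA^1_t\times(S_p\setminus\{a=0\})\big)/\Gm\big],
\]
which is smooth. Since $e$ has degree zero, the family near $T^\circ$ is pulled back along $(a',e)$, independently of $t$. By openness of versality and homogeneity, $S_p$ is versal for the singularities of $T^\circ$. This completes the induction.

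On $\tB$ every $q$ is a node and every $S_q$ is a line. So the boundary is the preimage of the coordinate hyperplanes.
\end{proof}

We recall the construction of \cite[\S\S2--3]{CML}. For an ADE singularity with root system $\Phi$, the base $S$ is the quotient $V/W$ of the complexified root space by the Weyl group. The singularities of the fiber over $\beta\in V$ correspond to the irreducible factors $\Phi'$ of the set of roots vanishing at $\beta$. Near $\beta$, the map $V\to V/W$ is the product of the corresponding covers with a smooth factor. The Weyl cover of the deformation space of an ADE curve is obtained by pulling back the product of the maps $V\to V/W$. The wonderful blow-up blows up the strata $\Phi'^\perp$ with $\Phi'$ irreducible, in order of decreasing rank.

\begin{pro}\label{proweyl}
For a mini-versal deformation of an ADE curve, the normalized pull-back of $\tB$ to the Weyl cover is the wonderful blow-up, with a square root taken along each boundary component of type $A_{2n}$. In particular, the coarse space of $\tB$ is the quotient of the wonderful blow-up by the Weyl group.
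\end{pro}
\begin{proof}
By Theorem \ref{teomain} we may run the construction on the Weyl cover. The $a_l$ are basic invariants of $W$. As polynomials on $V$ they have degrees $\theta d_l$, where $\theta$ is the Coxeter number divided by $\deg f$:
\[
\begin{array}{c|ccccccc}
&A_{2n}&A_{2n+1}&D_{2n+1}&D_{2n}&E_6&E_7&E_8\\\hline
\deg f&4n+2&2n+2&4n&2n-1&12&9&15\\
\theta&1/2&1&1&2&1&2&2
\end{array}
\]
Their only common zero is the origin. So $h_p$ is $\theta$ times the order of the ideal of the origin in $V$. By \eqref{eqlift}, the step at $p$ is the ordinary blow-up of the origin, followed by a square root of the exceptional divisor when $\theta=1/2$.

Write a point of this blow-up as $t^{1/\theta}\beta$ with $\beta\ne0$. Near the tails, the new family is pulled back along $\beta$. So the same computation applies to the singularities of the tails, and their loci are the strict transforms of the $\Phi'^\perp$. The Milnor number equals the rank, so these strata are blown up in order of decreasing rank.
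\end{proof}

\subsection{Minimality}
We need to control the unstable components of the tails. Let $Y$ be simple or simple elliptic with $\mu\ge2$. Let $i_0$ be a branch with $c_i$ maximal. From the list of equations, all other branches of $Y$ are smooth. The cases with $r\ge3$ are $D_{2n}$, $J_{10}$ and $X_9$. In these cases all branches are smooth, and their intersection numbers $m_{ij}$ satisfy
\begin{equation}\label{eqcontact}
m_{ij}\le\min(m_{i_0i},m_{i_0j})\qquad\text{for distinct }i,j\ne i_0.
\end{equation}

\begin{lem}\label{lemunst}
Let $T$ be a tail of $Y$, with $a'\ne0$.
\begin{enumerate}
\item[(a)] If the component through $q_{i_0}$ is unstable, then some component contains two of the $q_i$.
\item[(b)] At most one component of $T$ is unstable, and the singular point of $T$ on such a component is not a node.
\end{enumerate}
\end{lem}
\begin{proof}
The curve $T^\circ$ is defined by a polynomial with highest term $f$. The highest terms of its factors divide the branches of $Y$ among the components. By the weighted B\'ezout theorem, two components meet in $\bA^2$ with the same total multiplicity as their highest terms. In particular, any two components meet. If a component corresponds to a single smooth branch, its equation is linear in one variable with constant coefficient, so it is a smooth affine line.

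We first exclude the following configuration: $T$ has only one singular point $q$, and it has $r$ rational components, each with one branch at $q$. In that case Lemma \ref{lemtail} gives $\mu(q)=\mu(Y)$. A $\mu$-constant deformation of a plane curve is equisingular \cite[Ch.~II]{GLS}, so $q$ has the same type as $Y$. The type determines the weights and the Hilbert function, so $\iota(q)=\iota(Y)$. This contradicts Proposition \ref{prokey}(a).

(a) Suppose that each component contains only one $q_i$, and that the component $L$ through $q_{i_0}$ is unstable. Let $q$ be the singular point of $T$ on $L$. The other components are affine lines meeting $L$ only at $q$. When $r\ge3$, the components $i$ and $j$ have contact at least $\min(m_{i_0i},m_{i_0j})$ at $q$. By \eqref{eqcontact} they meet nowhere else. For every $r$ we have reached the excluded configuration.

(b) Two unstable components meet, so they pass through the same singular point $q$. If $r\le3$, the third component, when there is one, is an affine line meeting them only at $q$. If $r=4$, the residual conic meets each of two distinct lines only at $q$, so it is a pair of lines through $q$. In each case we have the excluded configuration.

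By (a), an unstable component exists only if $r\ge2$. It then meets the rest of $T$ at its one singular point. The multiplicity of this intersection is at least two, because $Y$ is not a node.
\end{proof}

\begin{teo}\label{teomin}
Suppose that the fibers of $\sX\to B$ satisfy \eqref{star} and have only simple and simple elliptic singularities. Then $\tB\to\cG$ is an isomorphism.
\end{teo}
\begin{proof}
By Zariski's main theorem, it suffices to show that $\tB\to B\times\Mst$ is representable and quasi-finite. The fibers of $\sX_N$ are semi-stable, so the stable components of every tail survive in the stabilization.

\smallskip
\emph{Representability.}
Take a nontrivial automorphism of a point of $\tB$, and consider the first $B_j$ in which its image is nontrivial. For some point $p$ blown up at that step, it acts on $T^\circ\subset\bA^2$ through an element $\gamma\ne1$ of $\Gm$. The two weights on $\bA^2$ are coprime, so the fixed locus of $\gamma$ lies in one coordinate axis.

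Suppose that $\gamma$ acts trivially on all stable components of $T$. By Lemma \ref{lemunst}, $T$ has a stable component and at most one unstable one. So $T^\circ$ consists of the axis and at most one unstable component. The axis then has at most two special points, which contradicts its stability. Hence the automorphism acts nontrivially on the stable curve.

\smallskip
\emph{Quasi-finiteness.}
Suppose that a smooth complete curve $\Sigma$ maps nonconstantly to the coarse space of $\tB$ and to a point of $B\times\overline M_g$. After a finite cover it lifts to $\tB$, and for some $j$ it maps to a point of $B_j$ but nonconstantly to $B_{j+1}$. Then for some $p$ it maps nonconstantly to the weighted projective stack with coordinates $a'$. So $E_p\cdot\Sigma<0$.

Let $T_s$, for $s\in\Sigma$, be the tails at $p$. Let $T'_s$ be the preimage of $T_s$ in $\sX_N$, a semi-stable curve marked by the $q_i$. The clutching morphisms are finite, so the stable models of the $T'_s$ are all isomorphic.

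The equation $\xi\zeta=t^{k_i}$ shows that the cotangent line of $T'_s$ at $q_i$ has degree $-k_iE_p\cdot\Sigma>0$ on $\Sigma$. For the stable models this degree is zero. So for each $i$ there is a point $s_i\in\Sigma$ at which the component $L$ of $T_{s_i}$ through $q_i$ is unstable.

Let $q$ be the singular point of $T_{s_i}$ on $L$. It is not a node, so its preimage in $T'_{s_i}$ is a connected curve. Since $\mu(q)\ge2$, this preimage is not a chain of rational bridges. Hence, in the stable model, $q_i$ lies on a component over $q$. By Lemma \ref{lemunst}(b), the other marked points stay on components of $T_{s_i}$. So $q_i$ is the only marked point on its component of the stable model.

The stable model does not depend on $s$, so this conclusion holds for all $i$ at once. On the other hand, Lemma \ref{lemunst}(a) shows that $T_{s_{i_0}}$ has a component containing two marked points. That component is stable by Lemma \ref{lemtail}, a contradiction.
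\end{proof}

\begin{cor}
For an ADE curve satisfying \eqref{star}, the quotient of the wonderful blow-up by the Weyl group is the normalized graph of $B\dashrightarrow\overline M_g$.
\end{cor}
\begin{proof}
Combine Proposition \ref{proweyl} and Theorem \ref{teomin}.
\end{proof}

\section{Explicit reduction in the $T_{2,m,n}$ case}\label{seccusp}
We finish by carrying out the first step for the singularities
\[
T_{2,m,n}:\quad x^2y^2=x^m+y^n,\qquad(m,n)=(3,7)\text{ or }(4,5),
\]
which are not quasi-homogeneous. The computation proves the remaining part of the Main Theorem.

\begin{teo}\label{teoconv}
Let $\sX\to B$ be a mini-versal deformation of a curve $X$ with planar singularities satisfying \eqref{star}. Suppose that some singularity of $X$ is neither simple nor simple elliptic. Then over every neighborhood of $[X]$ there is a point of $\cG$ at which the boundary does not have normal crossings.
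\end{teo}

The proof takes up the rest of the section.

\subsection{Reduction to $T_{2,3,7}$ and $T_{2,4,5}$}
Such a singularity deforms to one of these two, as we now recall (see \cite{AGV} for the normal forms).

Suppose first that it has multiplicity three. As it is not simple, it has an equation $x^3+b_1(y)x+b_0(y)$ with $y^4\mid b_1$ and $y^6\mid b_0$. As it is not $J_{10}$, its leading cubic in $x$ and $y^2$ has a repeated factor, which we may take to be $x$. Adding small general multiples of $x^2y^2$ and $y^7$ gives $T_{2,3,7}$.

Suppose next that it has multiplicity at least four. As it is not $X_9$, we may assume that its quartic part is divisible by $x^2$. Adding small general multiples of $x^4$, $x^2y^2$ and $y^5$ gives $T_{2,4,5}$.

By openness of versality we can smooth all other singular points. So there are points $b\in B$, arbitrarily close to $[X]$, such that $X_b$ has a single singularity $p$, of one of these two types. The family is versal for $p$, and $X_b$ satisfies \eqref{star} by Remark \ref{remstar}.

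\subsection{The chart}
Consider the complete intersection
\[
Y:\quad xy=0,\quad z^2=x^m+y^n .
\]
Give $(x,y,z)$ the degrees $(14,6,21)$ in the first case and $(5,4,10)$ in the second. By Example \ref{exagr}, $Y$ is its own graded model.

Its module $T^1_Y$ is the quotient of $\sO_Y^2$ by the vectors $(y,-mx^{m-1})$, $(x,-ny^{n-1})$ and $(0,z)$. Projecting to the first factor, we see that it is an extension of $\bC[z]/(z^2)$ by $\bC[x,y]/(xy,x^m,y^n)$. So a graded versal family is
\[
xy=a_0+ez,\qquad z^2=P(x)+Q(y),
\]
where $P$ and $Q$ are monic of degrees $m$ and $n$, and $Q(0)=0$. The parameter $e$ has degree $-1$. The other $m+n$ parameters have positive degree.

When $e=1$ and the other parameters vanish, the fiber is $T_{2,m,n}$. The slice $e=1$ is transverse to the $\Gm$-orbits, so it is versal for this singularity by Fact \ref{factvers}. Its dimension $m+n$ is the Tjurina number of $T_{2,m,n}$, so it is mini-versal. We thus get a chart at $p$ in which $B$ maps smoothly to the slice $e=1$.

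\subsection{The blow-up and its boundary}
Over a neighborhood of $b$, the first step is the weighted blow-up of the $m+n$ parameters of positive degree. So $B_1$ is smooth. By Proposition \ref{protail}, the family near the tails is
\[
xy=a'_0+tz,\qquad z^2=P'(x)+Q'(y),
\]
where the primes denote the rescaled coefficients.

Let $s\in B_1$ be a point over $b$ with $t=a'_0=0$ and with $P'$ and $Q'$ general. The tail at $s$ is the union of the two smooth curves
\[
z^2=P'(x)\qquad\text{and}\qquad z^2=P'(0)+Q'(y).
\]
Both have positive genus. They meet in the two nodes $(0,0,\pm z_0)$, where $z_0^2=P'(0)\ne0$. The fiber is nodal, so $\tB=B_1$ near $s$.

Near either node we can eliminate $z$, and the equation becomes
\[
xy-a'_0\mp t\sqrt{P'(x)+Q'(y)}=0 .
\]
The critical value of the left side is $-(a'_0\pm tz_0)$ modulo $t^2$. So the boundary near $s$ consists of three smooth divisors:
\[
t=0,\qquad a'_0+tz_0+O(t^2)=0,\qquad a'_0-tz_0+O(t^2)=0 .
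\]
They are distinct, and they all contain the codimension two locus $t=a'_0=0$. Hence the boundary does not have normal crossings at $s$.

\subsection{Comparison with the minimal resolution}
It remains to show that $\tB\to\cG$ is an open immersion near $s$. By Zariski's main theorem, it is enough that $\tB\to B\times\Mst$ be representable and quasi-finite at $s$.

An automorphism of $s$ is an element $\gamma\in\Gm$. It acts on the tangent line of the tail at $q_i$ by $\gamma^{-k_i}$. The $k_i$ have greatest common divisor one and the tail is stable, so the morphism is representable at $s$.

Now consider points near $s$ with the same image in $B\times\overline M_g$. They have $t=0$, because they lie over $b$. They have $a'_0=0$, because the two nodes persist. Their marked tails lie in finitely many isomorphism classes, since the clutching morphisms are finite.

On the two components of such a tail, the divisors of $x$ and $y$ are determined by the nodes and the marked points. So the tail determines $x$ and $y$ up to scalars $\alpha$ and $\beta$. The branch points of these two functions then determine the monic polynomials $P'$ and $P'(0)+Q'$. Both polynomials have the same nonzero constant term, which forces $\alpha^m=\beta^n$. As $m$ and $n$ are coprime, such a rescaling comes from the action of $\Gm$. Therefore $s$ is isolated in its fiber. This proves Theorem \ref{teoconv}.\qed

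\end{document}
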